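# Non-escape of mass for arithmetic quantum limits on locally symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no mass escapes along a non-degenerate sequence of Hecke–Maass cusp forms on a congruence locally symmetric space. The group may be of any type and rank, including $F_4,E_6,E_7,E_8$, and nothing is assumed about the Satake parameters. For arbitrary cuspidal Hecke eigenfunctions we prove exponential decay of mass in the cusps, with the loss of one logarithm.

## 1. Introduction

### 1.1. Background

The quantum unique ergodicity conjecture of Rudnick and Sarnak [RS] predicts that the measures $|\phi_j|^2dx$ attached to high-frequency eigenfunctions become uniform. Lindenstrauss [Lin] proved it for Hecke–Maass forms on arithmetic surfaces, except that on a non-compact surface the limit might have mass less than $1$. Soundararajan [Sou] excluded this on the modular surface. Zaman [Zam] treated $\mathrm{SL}_2$ over number fields, and de Faveri and Shem-Tov [FS] treated a quotient of hyperbolic $4$-space. Without Hecke operators, Cohen, Li and Tao [CLT] showed that on a finite-area hyperbolic surface not all of the mass can escape.

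Silberman and Venkatesh [SV1, SV2] developed the higher rank theory for *non-degenerate* sequences. As they note in [SV2], their method does not control the total mass when the quotient is non-compact. We settle this question for every semisimple group.

### 1.2. Statement of results

Let $G$ be a connected, simply connected, isotropic semisimple group over $\mathbb Q$. Number fields are included by restriction of scalars. Fix a compact open subgroup $K_f=\prod K_p$, a maximal compact subgroup $K_\infty\subset G(\mathbb R)$, and put
$$X=G(\mathbb Q)\backslash G(\mathbb A)/K_f,\qquad Y=X/K_\infty .$$
A prime $p$ is *admissible* if it is sufficiently large and $G$ splits over $\mathbb Q_p$. These primes have positive density. A *Hecke eigenfunction* is an eigenfunction of the spherical Hecke algebra at every admissible prime.

Write $\mu_\phi=|\phi|^2dx$, and let $\operatorname{ht}(x)$ be the logarithmic torus coordinate of $x$ in a Siegel set. Up to bounded error, $|\operatorname{ht}(x)|$ is comparable to the distance from a base point.

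A *Hecke–Maass form* is a Hecke eigenfunction on $Y$ which is also an eigenfunction of the invariant differential operators. Let $\vartheta$ be the imaginary part of its spectral parameter. As in [SV1], a sequence is *non-degenerate* if $|\vartheta_j|\to\infty$ and every limit point of $\vartheta_j/|\vartheta_j|$ is regular.

**Theorem 1.** *Let $\phi_j$ be a non-degenerate sequence of Hecke–Maass cusp forms of unit norm. Every weak-\* limit $\mu$ of the $\mu_{\phi_j}$ is a probability measure. Moreover $\mu\{|\operatorname{ht}|>t\}\le Ce^{-\delta t}$, with $C,\delta>0$ depending only on $G$ and $K_f$.*

The second result has no archimedean hypothesis. Here $\nabla$ is the gradient formed from a basis of $\mathfrak g(\mathbb R)$ acting on the right.

**Theorem 2.** *There are $C,\delta>0$ such that every cuspidal Hecke eigenfunction $\phi\in L^2(X)$ of unit norm, with $\lambda=3+\|\nabla\phi\|_2<\infty$, satisfies*
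$$\mu_\phi\{|\operatorname{ht}|>t\}\le C(\log\lambda)\,e^{-\delta t}\qquad(t\ge0).$$

We do not remove the logarithm for degenerate sequences or for holomorphic forms. For these, Theorem 2 confines any escaping mass to the range $|\operatorname{ht}|\ll\log\log\lambda$.

### 1.3. Sketch of the argument

On the modular surface, a Hecke relation passes from a Fourier index $n$ prime to $p$ to the index $np$ or $np^2$. If $n$ has few prime factors of size $P$, then summing over these primes gains a power of $P$. This amplification is due to Soundararajan [Sou]. It was carried out for non-multiplicative coefficients in [FS].

We replace $n$ by an algebraic *datum*, and the condition $p\nmid n$ by good reduction of the datum at $p$. There are two difficulties.

The first is local: we must show that an eigenfunction cannot concentrate where the datum has good reduction. Both the eigenfunction and the representation induced from the stabilizer of the datum may be far from tempered. We compare their exponents. If the induced representation is not much worse, we cut a long Hecke operator in two using convexity of a Busemann function. If it is worse, one term of a suitable Hecke operator dominates all the others, and also the eigenvalue.

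The second difficulty is the number of bad primes. At height $t$ we may use primes up to $e^{\varepsilon t}$, while a Fourier index can have about $\log\lambda$ bad primes. This gives Theorem 2, but nothing for $t\ll\log\log\lambda$. In that range we use different data, namely the cusps visited by a geodesic during a short time. Their complexity does not depend on $\lambda$.

Several tools are borrowed. The Fourier expansion is a form of the Mackey–Duflo induction [Duf], and Lemma 3 is a quantitative form of the lift of [SV1]. Lemma 6 uses the method of Cowling, Haagerup and Howe [CHH], with weight functions like those of Benoist and Kobayashi [BK]. The optimal direction in Section 7 is chosen as in Kempf [Kem].

## 2. Preliminaries

### 2.1. Reduction theory

We use standard reduction theory [Bor]. Let $\Delta$ be the set of simple $\mathbb Q$-roots. For $\emptyset\ne\Theta\subset\Delta$ and $0<\theta<1$, put
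$$\Omega(\Theta,\theta,t)=\{x:\ |\operatorname{ht}(x)|\le t/\theta,\ \ \alpha(\operatorname{ht}(x))\ge\theta t\ \text{ for }\alpha\in\Theta\}.$$
For small $\theta$ and large $t$, the sets $\Omega(\{\alpha\},\theta,t)$ cover $\{t<|\operatorname{ht}|\le2t\}$. So it suffices to bound the mass of these regions.

Consider pairs $(Q,g)$ modulo $G(\mathbb Q)$, where $Q$ is a rational parabolic subgroup whose Levi factor omits exactly the simple roots in $\Theta$. The Levi component of $g$ has a logarithmic central coordinate $h(Q,g)$. Its remaining part has a Siegel coordinate, whose norm we call $u(Q,g)$. Both are invariant under $N_Q(\mathbb A)$ on the left. Both change by $O((1+|\xi|)\log p)$ under right multiplication by $K_pp^\xi K_p$.

Take $\varepsilon$ and then $\theta'$ small in terms of $\theta$, and take $t$ large. Put
$$I=\{h:\ |h|\le2t/\theta,\ \alpha(h)\ge\theta t/2\text{ for }\alpha\in\Theta\},\qquad\Omega'=\bigcup_{\beta\notin\Theta}\Omega(\Theta\cup\{\beta\},\theta',t).$$
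Call a pair *near* if $h$ is within $2\varepsilon t$ of $I$ and $u\le4\varepsilon t$. Then:

- **(R1)** Near pairs, modulo $K_f$, inject into $X$. Those with $u\ge\varepsilon t$ map into $\Omega'$.
- **(R2)** We have $\Omega(\Theta,\theta,t)\subset\Omega'\cup\Omega_0$, where the unit neighbourhood of $\Omega_0$ lies in the image of $\{h\in I,\ u\le2\varepsilon t\}$.

Fix a cutoff $f(Q,g)\in[0,1]$ with bounded gradient, invariant under $N_Q(\mathbb A)$ and $K_f$, equal to $1$ for $u\le2\varepsilon t$ and to $0$ for $u\ge3\varepsilon t$.

### 2.2. Data and Fourier expansion

A *datum* $c$ consists of proper parabolic subgroups $Q_1,\dots,Q_k$, where $1\le k\le3^{\dim G}$, and a chain of at most $\dim G$ subspaces of $\mathfrak g$, each with a linear form. Recording forms by their graphs, we view data as points in products of Grassmannians.

Let $G_c$ be the stabilizer of $c$. Write its identity component as $H=R\ltimes U$, with $R$ reductive and $U$ unipotent. Let $(\mathfrak z,\ell)$ be the last member of the chain, or zero if the chain is empty. We always require $Z=\exp\mathfrak z$ to be a normal unipotent subgroup of $G_c$. For rational $c$, the standard character $\psi$ of $\mathbb A/\mathbb Q$ gives a character $\psi_c=\psi\circ\ell\circ\log$ of $Z(\mathbb A)$.

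The datum is *terminal* in either of two cases:

- **Type I:** $\ell\ne0$, and $U/\exp(\ker\ell)$ is a Heisenberg group whose centre is the image of $Z$.
- **Type II:** $U=1$.

Put $\mathcal W=\mathfrak u/\mathfrak z$, which may be zero. In both cases there is a proper parabolic subgroup $\mathsf P=MN$ with $R\subset M$ and $U\subset N$. For type I this is the Borel–Tits theorem [BT]. For type II we take $Q_1$.

A *family* is a function $w(c,g)$ of a rational datum and $g\in G(\mathbb A)$. It is invariant under $G(\mathbb Q)$ acting diagonally and under $K_f$, and satisfies $w(c,zg)=\psi_c(z)w(c,g)$. Its norm is given by
$$\|w\|^2=\sum_{c\bmod G(\mathbb Q)}\int_{G_c(\mathbb Q)\backslash G(\mathbb A)}|w(c,g)|^2dg.$$
The *complexity* of $(c,g)$ is the infimum, over $\gamma\in G(\mathbb Q)$, of the sum of the logarithmic heights of $\gamma c$ and of the adelic matrix $\gamma g$. Near pairs have complexity $O(t)$.

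**Lemma 1.** *Functions $w_0(Q,g)$ with zero constant term along $N_Q$ embed isometrically, $w_0\mapsto w$, into families on data of type I. The embedding commutes with Hecke operators and with multiplication by functions of $h$.*

*Suppose that $w_0=1_J(h)w_1$ is supported in complexity at most $\mathcal K$, where $\mathcal K\ge1$, and that $\|1_J(h)\nabla w_1\|\le e^{\mathcal K}$. Then the part of $w$ of complexity greater than $C\mathcal K$ has squared norm $O(e^{-\mathcal K})$.*

*Proof.* Start with $c=(Q)$. At each stage put $\bar U=U/\exp(\ker\ell)$. The image $\bar Z$ of $Z$ is central in $\bar U$. If the centre of $\bar U$ is larger than $\bar Z$, let $Z'$ be its preimage. Otherwise, if the centre of the second centre $Z_2$ of $\bar U$ is larger than $\bar Z$, let $Z'$ be the preimage of that group. If neither holds, stop.

The group $Z'$ is normal in $G_c$ and abelian modulo $\exp(\ker\ell)$. Expand in a Fourier series on $Z'(\mathbb Q)\backslash Z'(\mathbb A)$. The coefficients are indexed by the rational extensions $\ell'$ of $\ell$, and form a family on the data $(c,\mathfrak z',\ell')$. This operation is an isometry by Parseval's formula, and it commutes with right translations and with $h$. The process ends because $\dim Z$ increases.

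If it ends with $\ell=0$, then $Z=N_Q$ and the coefficient vanishes. If it ends with $\ell\ne0$, then $Z_2$ is a Heisenberg group, and $\bar U$ is the product of $Z_2$ and its centralizer. This centralizer is normal and meets $Z_2$ in $\bar Z$, so by nilpotence it equals $\bar Z$. Thus the datum has type I.

For the last claim, consider one step at a point of complexity $O(\mathcal K)$. Then $\mathfrak z'$ has an integral basis of size $e^{O(\mathcal K)}$, so the whole $Z'(\mathbb A)$-orbit has complexity $O(\mathcal K)$. Invariance under $K_f$ bounds the denominators of the $\ell'$ that occur by $e^{O(\mathcal K)}$. Derivatives along the basis are at most $e^{O(\mathcal K)}$ times the right gradient. By Parseval's formula, for $C'$ large the forms $\ell'$ of size greater than $e^{C'\mathcal K}$ contribute $O(e^{-\mathcal K})$ in total. All other new data have complexity $O(\mathcal K)$. Now iterate. ∎

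### 2.3. Good reduction

**Lemma 2.** *The terminal data can be partitioned into finitely many $G$-stable locally closed subschemes $\mathcal C$, defined over some $\mathbb Z[1/n_0]$, such that the following hold for admissible $p$.*

1. *If $c\in\mathcal C(\mathbb Z_p)$, then $H,R,U,Z,\mathsf P,M,N$ can be taken smooth over $\mathbb Z_p$, with the relations above and with $R$ reductive. In type I, $\ell$ is primitive and $\ell([\cdot,\cdot])$ is unimodular on $\mathcal W$.*
2. *For such $c$ and $g\in G(\mathbb Q_p)$, we have $g^{-1}c\in\mathcal C(\mathbb Z_p)$ if and only if $g\in H(\mathbb Q_p)K_p$.*
3. *A point of $\mathcal C(\mathbb Q)$ of logarithmic height $b$ lies in $\mathcal C(\mathbb Z_p)$ for all but $O(1+b)$ primes.*

*Proof.* Terminal data form a constructible set. Use Noetherian induction, generic smoothness and Rosenlicht's theorem, and then spread out. We obtain strata on which the stabilizers are smooth with finite étale component groups, the structures in (1) exist étale-locally, and a geometric quotient exists with smooth orbit maps. The choices of Levi factors form torsors under smooth connected groups. They therefore exist over $\mathbb Z_p$, by Lang's theorem and Hensel's lemma.

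In (2), if $g^{-1}c\in\mathcal C(\mathbb Z_p)$, the transporter from $g^{-1}c$ to $c$ is a $G_c$-torsor over $\mathbb Z_p$ with the $\mathbb Q_p$-point $g$. Its quotient by $H$ is finite étale, so the image of $g$ extends to a $\mathbb Z_p$-point. The fibre over that point is an $H$-torsor, and so has a $\mathbb Z_p$-point. The converse is clear.

For (3), choose a homogeneous polynomial that vanishes on the boundary of $\mathcal C$ but not at the given point. Every exceptional prime divides its value. ∎

For $c\in\mathcal C(\mathbb Q)$, call $p$ *good* for $(c,g)$ if $g_p^{-1}c\in\mathcal C(\mathbb Z_p)$, and *bad* otherwise. A pair of complexity at most $\mathcal K$ has $O(1+\mathcal K)$ bad primes.

## 3. The amplification inequality

### 3.1. Statement of result

For a dominant cocharacter $\xi$, let $T_\xi=T_{p,\xi}$ be the Hecke operator given by $p^{-\langle\rho,\xi\rangle}1_{K_pp^\xi K_p}$. Extend the notation by Weyl invariance. Given $g_1,\dots,g_k\in G(\mathbb R)$, put $h(c,g)=(h(Q_i,gg_i))_i$. Write $1_I$ for the cutoff to $h\in I$.

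**Theorem 3.** *There are $C,\delta_0>0$, depending only on $G$ and $K_f$, with the following property. Let $w$ be a family on terminal data with $\|w\|\le1$, and let $P\ge C$ and $\mathcal K\ge1$. For each admissible $p\in[P,2P]$, let $\chi_p$ be the Hecke character of a spherical unitary representation.*

*Let $I$ be any measurable set and $I^+$ its $C\log P$-neighbourhood. Put*
$$\mathcal E=\max_p\sum_{|\xi|\le C}\|1_{I^+}(T_{p,\xi}-\chi_p(T_{p,\xi}))w\|^2,$$
*and let $\mathcal R$ be the squared norm of the part of $w$ of complexity greater than $\mathcal K$. Then*
$$\|1_Iw\|^2\ll\mathcal KP^{-1/3}+P^{-\delta_0}+P^C(\mathcal E+\mathcal R).$$

The proof occupies Sections 6 and 7.

### 3.2. Theorem 3 implies Theorem 2

We show by downward induction on $|\Theta|$ that, for each $\theta$, there is $\delta>0$ with
$$\mu_\phi(\Omega(\Theta,\theta,t))\ll(\log\lambda)e^{-\delta t}.$$
Thus we may assume $\mu_\phi(\Omega')\ll(\log\lambda)e^{-\delta't}$. When $\Theta=\Delta$, the set $\Omega'$ is empty.

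Let $w_0=f\phi$ on near pairs, and $w_0=0$ elsewhere. By (R1), $\|w_0\|\le1$. By cuspidality, Lemma 1 applies and gives a family $w$.

Take $P=e^{\varepsilon_1t}$ with $\varepsilon_1$ small. Over $I^+$, the function $w_0$ fails to satisfy the Hecke equations only where $f$ varies. Hence (R1) gives $\mathcal E\ll P^{O(1)}\mu_\phi(\Omega')$. Lemma 1 gives $\mathcal R\ll e^{-t}$ for some $\mathcal K\ll t+\log\lambda$. By (R2) and Theorem 3,
$$\mu_\phi(\Omega(\Theta,\theta,t))\ll(t+\log\lambda)P^{-1/3}+P^{-\delta_0}+P^{O(1)}\big(e^{-t}+(\log\lambda)e^{-\delta't}\big).$$
For small $\varepsilon_1$ this completes the induction. Summing over dyadic $t$ proves Theorem 2. ∎

## 4. Two lemmas on the geodesic flow

Let $\mathfrak a_\infty$ be the Lie algebra of a maximal $\mathbb R$-split torus. Fix $X_0\in\mathfrak a_\infty$ on which no non-zero weight of $\bigwedge\mathfrak g$ vanishes, and put $a_s=\exp(sX_0)$.

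**Lemma 3.** *There is $c>0$ with the following property. Let $\phi$ be a Hecke–Maass cusp form of unit norm, with $\vartheta/|\vartheta|$ in a fixed compact set of regular directions and $\lambda=|\vartheta|$ large. The $G(\mathbb R)$-representation generated by $\phi$ contains a unit vector $\tilde\phi$ with $\|\nabla\tilde\phi\|\ll\lambda$, whose measure $\tilde\mu$ satisfies:*

1. *$\tilde\mu(F)=\mu_\phi(F)+O_F(\lambda^{-c})$ for $F\in C_c^\infty(Y)$;*
2. *$\tilde\mu(F(\cdot\,a_s))=\tilde\mu(F)+O(\lambda^{-c}e^{C|s|}\|\nabla F\|_\infty)$ for bounded smooth $F$ on $X$.*

*Proof.* For large $\lambda$, the representation $\pi$ is the unitary principal series on $L^2(M_\infty\backslash K_\infty)$ with parameter $i\vartheta$; see [SV1]. Extend $\hat\vartheta=\vartheta/\lambda$ to $\mathfrak g$ by orthogonal projection. Then
$$\pi(V)=i\lambda m_V+D_V,\qquad m_V(k)=\hat\vartheta(\operatorname{Ad}(k)V),$$
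where $D_V$ is a first-order operator independent of $\lambda$.

By regularity, the functions $m_V$ embed $M_\infty\backslash K_\infty$ in $\mathfrak g^*$, uniformly in $\hat\vartheta$. Let $\tilde\phi$ be the normalized pullback of a bump function of width $\lambda^{-\epsilon}$ at $\hat\vartheta$, with $\epsilon$ small. Then
$$\pi(V_1)\cdots\pi(V_n)\tilde\phi=\prod_j i\vartheta(V_j)\cdot\tilde\phi+O(\lambda^{n-\epsilon}).\tag{1}$$

Let $\mathbf F$ be the compression to $\pi$ of multiplication by $F$. The commutator $[\pi(V),\mathbf F]$ is the compression of $VF$.

In the first claim, $\mathbf F$ commutes with $K_\infty$. So it is bounded on the Sobolev space $H^1$, and $\mathbf F1=\mu_\phi(F)1$. It follows that
$$\|[m_V,\mathbf F]v\|\ll|V|\lambda^{-1}\|v\|_{H^1}.$$
Duhamel's formula gives $\|[\mathbf F,e^{im_V}]1\|\ll(1+|V|)^2/\lambda$. Fourier inversion of the bump function now gives
$$\mathbf F\tilde\phi=\mu_\phi(F)\tilde\phi+O(\lambda^{O(\epsilon)-1}).$$

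For the second claim, let $q$ be a homogeneous invariant polynomial on $\mathfrak g^*$. Its symmetrization acts on $\pi$ by a scalar, and so commutes with $\mathbf F$. Expand this commutator, take its matrix coefficient at $\tilde\phi$, and use (1). We get
$$\tilde\mu(dq(\hat\vartheta)F)\ll\lambda^{-\epsilon}\|\nabla F\|_\infty.$$
The differentials $dq(\hat\vartheta)$ span the centre of the centralizer of $\hat\vartheta$, which contains $\mathfrak a_\infty$. So the same bound holds for $\tilde\mu(X_0F)$. Integrate in $s$. ∎

Put $d_0=\dim G$. Define sets of times by $\mathcal T_0=\{0\}$ and
$$\mathcal T_{j+1}=\mathcal T_j+\{k_1,k_2,k_3\}L_j,\qquad L_j=C_1(t+\max\mathcal T_j).\tag{2}$$
Here $0<k_1<k_2<k_3$ are arbitrary integers, depending on $j$. A *block* of level $j$ is one of the translates of $\mathcal T_j$ from which $\mathcal T_{d_0}$ is built.

**Lemma 4.** *Let $C_1$ be large in terms of $\theta$. Suppose that $(Q_s,ga_s)$ is a near pair for every $s\in\mathcal T_{d_0}$. Then for some block $\mathcal B$, the identity component $H_{\mathcal B}$ of $\bigcap_{s\in\mathcal B}Q_s$ is reductive.*

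*Proof.* Suppose not. Let $\mathcal B$ have level $j+1$, with first and last sub-blocks $\mathcal B'$ and $\mathcal B''$. We show that $H_{\mathcal B}=H_{\mathcal B'}=H_{\mathcal B''}$ is impossible. The largest dimension of these groups then drops at every level, which is a contradiction.

Assume equality. Apply the Borel–Tits construction to the unipotent radical of $H_{\mathcal B}$, obtaining a proper rational parabolic subgroup. Let $v$ be a rational Plücker vector of its nilradical.

This construction uses boundedly many intersections, normalizers and Killing-orthogonal complements, each of which increases heights at most polynomially. We can start it from either $\mathcal B'$ or $\mathcal B''$. Hence the adelic norm $n(s)$ of $\operatorname{Ad}(ga_s)^{-1}v$ satisfies
$$\log n(s)\ll t+\max\mathcal T_j\qquad(s\in\mathcal B'\cup\mathcal B'').$$

Let $s$ lie in the middle sub-block. Each real component of non-zero weight is an exponential function of time. So at $s$ it is smaller than the above bound by a factor $e^{-c(L_j-\max\mathcal T_j)}$.

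These components control the whole norm. Indeed, the $G(\mathbb R)$-orbit of the line through $v$ is compact. It misses the zero weight space, since a line in it fixed by the split torus has as its weight the sum of the roots in a nilradical.

For large $C_1$ we conclude that $n(s)$ is smaller than any prescribed power of $e^{-t}$. But at a point of height $O(t)$, every non-zero rational vector has adelic norm at least $e^{-O(t)}$. ∎

## 5. Theorem 3 implies Theorem 1

Let $\phi=\phi_j$ with $j$ large. The lift $\tilde\phi$ is a cuspidal Hecke eigenfunction. We prove, uniformly in $j$ and by downward induction on $|\Theta|$, that
$$\tilde\mu(\Omega(\Theta,\theta,t))\ll e^{-\delta t}.\tag{3}$$
Summing over dyadic $t$ and applying Lemma 3(1) then proves Theorem 1.

Theorem 2 gives (3) for $t\ge A\log\log\lambda$, with $A$ large in terms of $\theta$. So assume that $t$ is large and $t\le A\log\log\lambda$. By (R2) and induction, it suffices to rule out $\tilde\mu(\Omega_0)\ge e^{-\delta t}$ for small $\delta$.

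Suppose this inequality holds. Choose a smooth $F_0:X\to[0,1]$ with bounded gradient, equal to $1$ on $\Omega_0$ and supported in its unit neighbourhood. We construct
$$F_{j+1}(x)=\prod_{i=1}^3F_j(xa_{k_iL_j})$$
inductively, together with the sets (2).

Put $m_j=\tilde\mu(F_j)$ and $n=\lceil100m_j^{-3}\rceil$. Lemma 3(2) and Hölder's inequality give
$$\int\Big(\sum_{k=1}^nF_j(xa_{kL_j})\Big)^3d\tilde\mu\ge(nm_j/2)^3.$$
Terms with a repeated index contribute at most $3n^2$. So some $k_1<k_2<k_3\le n$ give $m_{j+1}\ge m_j^3/16$. After $d_0$ steps,
$$m_{d_0}\ge e^{-O(\delta t)},\qquad\max\mathcal T_{d_0}\le e^{O(\delta t)}.\tag{4}$$
For small $\delta$, all these times are at most $(\log\lambda)^{1/2}$. The errors in Lemma 3(2) are therefore $O(\lambda^{-c/2})$, which justifies its use at every step.

For a block $\mathcal B$, consider the type II data $c=(Q_s)_{s\in\mathcal B}$. Define
$$w_{\mathcal B}(c,g)=\tilde\phi(g)\prod_{s\in\mathcal B}f(Q_s,ga_s)$$
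when all the pairs $(Q_s,ga_s)$ are near, and $w_{\mathcal B}=0$ otherwise. By (R1), $\|w_{\mathcal B}\|\le1$. By (R2) and Lemma 4,
$$m_{d_0}\le\sum_{\mathcal B}\|1_{I^{\mathcal B}}w_{\mathcal B}\|^2.$$

The support of $w_{\mathcal B}$ has complexity $O(t+\max\mathcal T_{d_0})$. So we may apply Theorem 3 with $\mathcal R=0$, $\mathcal K=e^{O(\delta t)}$ and $P=e^{\varepsilon_1t}$. As in Section 3.2,
$$\mathcal E\ll P^{O(1)}\sum_{s\in\mathcal B}\tilde\mu(\Omega'a_{-s})\ll P^{O(1)}e^{-\delta't}.$$
The last step uses Lemma 3(2) for a smooth majorant of $\Omega'$, and the induction hypothesis.

Choose $\varepsilon_1$ small in terms of $\delta'$, and then $\delta$ small in terms of $\varepsilon_1$. We obtain $m_{d_0}\ll e^{-\delta''t}$ with $\delta''$ independent of $\delta$. This contradicts (4). ∎

## 6. Proof of Theorem 3: auxiliary results

Fix an admissible prime $p$ and $c\in\mathcal C(\mathbb Z_p)$. We identify groups with their $\mathbb Q_p$-points, use a subscript $0$ for $\mathbb Z_p$-points, and put $K=G_0$.

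Choose maximal split tori $S\subset R$ and $T\subset M$ over $\mathbb Z_p$ with $S\subset T$, and a Borel subgroup $B$ with $T\subset B\subset\mathsf P$. Give the cocharacter lattice $X_*$ of $T$ an integral inner product invariant under the Weyl group $W$. Only finitely many configurations of roots and weights occur as $p$ and $c$ vary.

For an $S$-module $V$, let $|V|(\eta)$ be the sum of $|\langle\beta,\eta\rangle|$ over its weights, with multiplicity. Fix a bounded $a\in X_*$, central in $M$ and positive on the roots of $N$. Let $\operatorname{pr}$ be the orthogonal projection onto $a^\perp$.

### 6.1. Satake transforms

For finitely supported $F$ on $G/K$, put
$$\mathcal SF=\sum_gF(g)p^{-\langle\rho,\eta(g)\rangle}e^{\eta(g)},\qquad g\in N_Bp^{\eta(g)}K.$$
We use the following facts.

- **(S1)** [Mac] The transform $\mathcal ST_\xi$ is supported in the convex hull of $W\xi$. Its coefficients are non-negative, are $O_\xi(1)$ uniformly in $p$, and equal $1$ on $W\xi$. The same holds for the constant term along $N$, and for the group $R$. For $\eta\in W\xi$, the part of $Kp^\xi K$ in $NM_0p^\eta M_0$ is $\mathsf P_0p^\eta\mathsf P_0$.
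- **(S2)** [HKP] The map $\mathcal S$ is a bijection from left Iwahori-invariant functions onto $\mathbb C[X_*]$, linear over the spherical Hecke algebra. The preimage of $e^\eta$ is supported within distance $O_\eta(1)$ of the origin, with values $O_\eta(p^{O_\eta(1)})$.

### 6.2. Induced representations

Let $\pi$ be a unitary representation of $H$ on which $Z$ acts by $\psi_c$. By the Stone–von Neumann theorem, $\pi=\tau\otimes\omega$. Here $\omega$ is the Weil representation attached to $\mathcal W$, and $\tau$ is a genuine representation of the pullback to $R$ of the metaplectic cover [MVW]. In type II, $\omega$ is trivial.

The cover splits over $R_0$, and the Satake isomorphism holds for it [Wei, Theorem 7.2]. Its transforms are bounded in absolute value by the linear ones, with equality at the extreme points.

Decompose $\tau^{R_0}$ under the spherical Hecke algebra. Each spectral point has a dominant real part $y\in X_*(S)\otimes\mathbb R$, in units of $\log p$. Unitarity gives $|y|\ll1$ and $-w_0y=y$, where $w_0$ is the long Weyl element of $R$. For dominant $\eta$, the spherical function satisfies
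$$|\varphi_\tau(p^\eta)|\ll_\eta p^{\langle y,\eta\rangle-|\mathfrak r|(\eta)/4}.\tag{5}$$
For fixed $p$ the implied constant grows polynomially in $\eta$. Define
$$\zeta_y(\eta)=\langle y,\eta\rangle-\tfrac14|\mathfrak m/\mathfrak r|(\eta)-\tfrac12|\mathfrak n/\mathfrak u|(\eta)-\tfrac14|\mathcal W|(\eta),$$
and let $r(y)$ be the maximum of $\zeta_y$ on the closed unit ball.

Put $\sigma=\operatorname{Ind}_H^{\mathsf P}\pi$ and $\Pi=\operatorname{Ind}_{\mathsf P}^G\sigma$. Restriction identifies $\Pi^K$ with $\sigma^{\mathsf P_0}$. For $F$ on $G/K$, define
$$\sigma[F]=\sum_{g\in\mathsf P/\mathsf P_0}F(g)\delta_{\mathsf P}^{1/2}(g)\sigma(g).$$
For spherical $F$ this is the usual Hecke operator. Let $E$ be the projection onto the $\mathsf P_0$-fixed vectors supported on $H\mathsf P_0$.

We also have $\sigma=\operatorname{Ind}_{RN}^{\mathsf P}(\tau\otimes\omega_N)$, where $\omega_N=\operatorname{Ind}_U^N\omega$. The range of $E$ is $\tau^{R_0}\otimes v_0$, where $v_0$ is the unit $N_0$-fixed vector supported on $UN_0$.

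**Lemma 5.** *For $n\in N$ and $g\in R_0p^\eta R_0$,*
$$|\langle\omega_N(ng)v_0,v_0\rangle|\le p^{-|\mathfrak n/\mathfrak u|(\eta)/2-|\mathcal W|(\eta)/4},$$
*with equality when $n=1$. The same bound holds for any two smooth compactly supported vectors, with a constant depending on them and on $p$.*

*Proof.* Let $U'$ be the preimage in $U$ of an $S$-stable Lagrangian over $\mathbb Z_p$. Then $\omega_N$ is induced from a character of $U'$, and $S$ acts geometrically up to scalars of modulus one.

Filter $N/U'$ by $S$-stable subgroups, each normal in the next with one-dimensional quotient. On a quotient of weight $\beta$, we intersect two balls whose radii have ratio $p^{\langle\beta,\eta\rangle}$. The normalized volume is at most $p^{-|\langle\beta,\eta\rangle|/2}$. When $n=1$ the balls are concentric and the phase is constant. Finally, $|\mathfrak n/\mathfrak u'|=|\mathfrak n/\mathfrak u|+|\mathcal W|/2$. ∎

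Define $\eta_M(g)$, up to the Weyl group of $M$, by $g\in NM_0p^{\eta_M(g)}K$.

**Lemma 6.** *Suppose that $\tau$ is generated by $\tau^{R_0}$, and that $r(y)\le r$ on its spectrum. Let $F$ be left $\mathsf P_0$-invariant, with $|F|\ll\sum_{|\xi|\le L}T_\xi$. If $|\operatorname{pr}\eta_M|\le L'$ on the support of $F$, then $\|\sigma[F]\|\ll_Lp^{rL'}$.*

*Proof.* We may assume that $\tau$ is irreducible. Take a smooth $v\in\sigma$, compactly supported modulo $H$, whose $\tau$-components are combinations of translates of the spherical vector. Such vectors are dense.

Let $m\in M_0p^\eta M_0$. Bound $\langle\sigma(nm)v,v\rangle$ by (5) and Lemma 5, and average over this double coset, which has volume $\asymp p^{|\mathfrak m|(\eta)/2}$. Only boundedly many double cosets $R_0p^{\eta'}R_0$ contribute. Each has $\eta'$ within bounded distance of a Weyl conjugate of $\eta$ under $M$, and has volume $\asymp p^{|\mathfrak r|(\eta')/2}$. By the definition of $\zeta_y$,
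$$|\langle\sigma(nm)v,v\rangle|\ll_{v,p}\Xi_M(m)(1+|\eta|)^{O(1)}p^{r|\eta|},$$
where $\Xi_M$ is the Harish-Chandra function.

Split $F$ into $O_L(1)$ pieces on which $\langle\eta_M,a\rangle$ is constant. For one piece, put $A=\sigma[F]^*\sigma[F]$. The kernel of $A^n$ is supported where $\langle\eta_M,a\rangle=0$ and $|\eta_M|\le2nL'$. Since $\Xi_M$ is a spherical function,
$$\langle A^nv,v\rangle\ll_{v,p}(1+nL')^{O(1)}p^{2nrL'}\big((\mathcal S|F|)(1)\big)^{2n}.$$
By (S1), $(\mathcal S|F|)(1)\ll_L1$. Take $2n$-th roots, let $n\to\infty$, and take the supremum over $v$. ∎

Let $D$ be $\sigma(p^a)$ followed by averaging over $N_0$. It is a contraction on $\sigma^{\mathsf P_0}$.

**Lemma 7.** *For $j\ge1$ we have $\|ED^jE\|\le p^{-1/2}$.*

*Proof.* Vectors in the image of $(D^j)^*=\sigma(p^{-ja})$ are fixed by $N_1=p^{-ja}N_0p^{ja}$, which contains $\exp(p^{-1}\mathfrak n(\mathbb Z_p))$. In type I, $\psi_c$ is non-trivial on $Z\cap N_1$, so such a vector vanishes at the identity. In type II, it is constant on the $[N_1:N_0]\ge p$ disjoint translates of $H\backslash H\mathsf P_0$ by $N_1$. ∎

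## 7. Concluding the proof of Theorem 3

Fix a rational terminal datum $c$, and pull $w(c,\cdot)$ back to the finite cover $H(\mathbb Q)\backslash G(\mathbb A)$. Let $E$ be the cutoff to the points where $p$ is good. If there are none, then $E=0$.

Otherwise, conjugate $c$ into $\mathcal C(\mathbb Z_p)$. As a representation of $G(\mathbb Q_p)$, the space of $\psi_c$-equivariant square-integrable functions has the form $\Pi$ of Section 6.2. By Lemma 2(2), the two meanings of $E$ agree.

Multiplication by $e^{i\langle b,h\rangle}$ twists $\tau$ by a unitary unramified character, and this does not change $y$. So the subrepresentations cut out by conditions on $y$ are stable under every $1_I$.

**Proposition 1.** *Apart from a summand killed by $E$, the representation $\Pi$ is an orthogonal sum of $O(1)$ subrepresentations cut out by conditions on $y$. On the $K$-fixed vectors of each,*
$$E=B(1-E)+B'+\sum_{|\xi|\le C}B_\xi\,(T_\xi-\chi_p(T_\xi)),\tag{6}$$
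*where $\|B\|\ll p^{1/4}$, $\|B'\|\ll p^{-\delta_0}$ and $\|B_\xi\|\ll p^C$. These operators move $h$ by at most $C\log p$.*

*Proof of Theorem 3.* Apply $1_I$ to (6), take squared norms, and sum over the orbits of data. After enlarging $C$,
$$\|1_Iw\|^2\ll p^{1/2}\|(1-E)w\|^2+p^{-2\delta_0}+p^C\mathcal E.$$
Average over the $\gg P/\log P$ admissible primes in $[P,2P]$. Since a point of complexity at most $\mathcal K$ has $O(\mathcal K)$ bad primes, the average of $\|(1-E)w\|^2$ is $O(\mathcal KP^{-1}\log P+\mathcal R)$. The theorem follows. ∎

*Proof of Proposition 1.* Write $\chi=\chi_p$, and let $\nu$ be the real part of its Satake parameter. By unitarity, $|\nu|\le\nu_0$ for a constant $\nu_0\ge1$. We split the spectrum according to whether $r(y)\le|\nu|+\epsilon$. The constant $\epsilon>0$ is chosen in Case 1.

Call an operator *negligible* if it has the form of the sum in (6). Every operator below is built from right translations by elements at bounded distance from the origin of the building, and from operators commuting with $h$. This gives the last assertion of the proposition.

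### Case 1: $r(y)\le|\nu|+\epsilon$

Choose an integer $n$ such that $n$ times the coweight lattice, denoted $X'$, lies in $X_*$. By [Ste], $\mathbb C[X_*]$ is free over $\mathbb C[X']^W$. Fix a basis, of size $d$ say.

Let $\mathcal V$ be the quotient of $\mathbb C[X_*]$ by the ideal generated by the kernel of $\chi$ on $\mathbb C[X']^W$. It has dimension $d$. The joint eigenvalues $x$ of $X_*$ on $\mathcal V$ have real parts in $W\nu$.

Take a small constant $\kappa_0$ and put $\kappa_{i+1}=\kappa_i^4$. For some $\kappa=\kappa_i$ with $i\le|W|$, no number $-\langle w\nu,a\rangle/|a|$ lies in $(\kappa^4,\kappa)$. Call $x$ *small* if $|x(a)|\le p^{-\kappa|a|}$, and set
$$q(z)=\prod_{x\text{ not small}}\big(1-z/x(a)\big),$$
with multiplicities. Its coefficients are $O(p^{d|a|\kappa^4})$, which is $O(p^{1/8})$. Also $q(e^a)$ maps $\mathcal V$ into the sum $\mathcal V_s$ of the small generalized eigenspaces.

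We claim that
$$q(D)=\text{a negligible operator}+O(p^{-\delta_0}).\tag{7}$$
Given this, (6) follows from Lemma 7 and the identity
$$E=Eq(D)-E(q(D)-1)(1-E)-E(q(D)-1)E.$$

Let $J\subset K$ be the preimage of $\mathsf P(\mathbb F_p)$. If $F$ is left $J$-invariant, then $D\sigma[F]=\sigma[F']$, where $F'$ is left $J$-invariant and $\mathcal SF'=e^a\mathcal SF$. So by (S2) and polynomial division, we can compute $q(D)\sigma[F]$ in $\mathcal V$, modulo negligible operators. In particular, (7) holds if no $x$ is small. Assume from now on that some $x$ is small, so that $|\nu|\ge\kappa$.

**A long Hecke operator.** Choose $\xi_0\in X'$ within $O(1)$ of a large multiple of $\nu/|\nu|$. By Newton's identities, among the first $|W|$ power sums of $|W|$ complex numbers, one is comparable to the corresponding power of their largest modulus. Hence for some $\xi=j\xi_0$ with $1\le j\le|W|$, the spherical function $\mathbf T$ with $\mathcal S\mathbf T=\sum_we^{w\xi}$ satisfies
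$$|\chi(\mathbf T)|\gg p^{|\nu|L-O(1/L)},\qquad L=|\xi|.\tag{8}$$
By (S1), $|\mathbf T|\ll_L\sum_{|\xi'|\le L}T_{\xi'}$.

Let $o$ be the vertex fixed by $K$. The function $b(go)=\langle\eta(g),a\rangle/|a|$ extends to a Busemann function on the building, and so is convex along geodesics. Put $s=\kappa/(2\nu_0)$, and write $\mathbf T=\mathbf T'+\mathbf T''$. Here $\mathbf T'$ is the restriction to those $g$ for which the initial slope of $b$ along $[o,go]$ is less than $-s$.

This slope depends only on the angle at $o$ with the ray in direction $-a$. The group $J$ fixes the germ of that ray. So both pieces are left $J$-invariant.

**The piece $\mathbf T''$.** By convexity, $\mathcal S\mathbf T''$ is supported where $|\eta|\le L$ and $\langle\eta,a\rangle\ge-sL|a|$. If $\nu'$ is the real part of a small $x$, then $\nu'/|\nu|$ and $\eta/L$ are at distance at least $s$. Therefore
$$|x(\eta)|\le p^{|\nu|L-\kappa s^2L/2}.$$

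On $\mathcal V_s$, the norm of $e^\eta$ is $O_L(p^{C_0}\max_{x\text{ small}}|x(\eta)|)$, with $C_0$ independent of $L$. To see this, apply Cauchy's formula to a basis of $X_*$. Enclose the eigenvalues in annuli of bounded ratio, whose boundaries stay at a fixed relative distance from them. The resolvents are $O(p^{O(1)})$, and a product of annuli containing no joint eigenvalue contributes zero.

By (8), the coordinates of $q(e^a)\mathcal S\mathbf T''/\chi(\mathbf T)$ in $\mathcal V$ are thus $O_L(p^{O(1)-\kappa s^2L/2})$, with the $O(1)$ independent of $L$. For large $L$, it follows that $q(D)\sigma[\mathbf T'']/\chi(\mathbf T)$ is negligible up to $O(p^{-1})$.

**The piece $\mathbf T'$.** Retract the building along $N$ onto the extended building of $M$, and then divide out the direction $a$. This maps a unit-speed geodesic to a path of speed $\sqrt{1-(b')^2}$. A geodesic from $o$ stays in one closed alcove for a distance bounded below. Hence
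$$|\operatorname{pr}\eta_M|\le L-c_0s^2$$
on the support of $\mathbf T'$, with $c_0>0$ depending only on $G$. Lemma 6 and (8) give
$$\|q(D)\sigma[\mathbf T']\|/|\chi(\mathbf T)|\ll_Lp^{\,d|a|\kappa^4+\epsilon L-c_0\kappa s^2+O(1/L)}.$$
Since $\kappa s^2=\kappa^3/(4\nu_0^2)$, the exponent is negative if we choose $\kappa_0$ small, then $L$ large, then $\epsilon$ small. These choices can be made uniformly over the finitely many values of $\kappa$.

Finally, $q(D)-q(D)\sigma[\mathbf T]/\chi(\mathbf T)$ is negligible. This proves (7).

### Case 2: $r(y)>|\nu|+\epsilon$

The admissible parameters $y$ with $r(y)\ge\epsilon$ form a compact set. So it suffices to prove (6) for $y$ in a small neighbourhood of a given $y_0$ in this set, independent of $p$ and $\chi$. Write $\zeta=\zeta_{y_0}$ and $r=r(y_0)$.

The function $\zeta(\eta)-|\eta|^2/2$ is strongly concave, and so has a unique maximizer $\eta^*$. It is dominant, $|\eta^*|=r$, and
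$$\zeta(\eta)\le r-|r\eta-\eta^*|^2/(2r)\qquad(|\eta|=1).\tag{9}$$
By uniqueness, $\eta^*$ is fixed by $-w_0$ and by the stabilizer of $y_0$ in the Weyl group of $R$. In particular, it lies in the span of the coroots of $R$.

Let $V$ be the smallest rational subspace containing $\eta^*$. Near the ray through $\eta^*$, the function $\zeta|_V$ is linear, and hence equals $\langle\eta^*,\cdot\rangle$. By Dirichlet's theorem there is $\xi\in V\cap X_*(S)$, as long as we wish, within distance $1/2$ of this ray. Then $\xi$ is dominant for $R$, and
$$\zeta(\xi)\ge r|\xi|-\frac r{4|\xi|}.\tag{10}$$

Decompose $ET_\xi E=\sum_\eta\Gamma_\eta$, where $\Gamma_\eta$ is the contribution of $NR_0p^\eta R_0$. Here $\eta$ is dominant for $R$ and lies in the convex hull of $W\xi$. The double coset $R_0p^\eta R_0$ has volume $\asymp p^{|\mathfrak r|(\eta)/2}$. The constant term of $T_\xi$ at $p^\eta$ is $O_\xi(p^{-|\mathfrak m|(\eta)/4})$. So (5) and Lemma 5 give
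$$\|\Gamma_\eta\|\ll_\xi\sup_yp^{\zeta_y(\eta)}.$$

Suppose that $\eta\ne\xi$. If $|\eta|<|\xi|$, then $|\eta|^2\le|\xi|^2-1$ by integrality. Otherwise $\eta\in W\xi$, and $|\eta-\xi|\gg_{y_0}|\xi|$, because an element of $W$ fixing $\eta^*$ fixes $V$. For long $\xi$, (9) gives in both cases
$$\zeta(\eta)\le r|\xi|-\frac r{2|\xi|}.\tag{11}$$

Now consider $\Gamma_\xi$. By the last part of (S1) and the equality in Lemma 5, it is the normalized Hecke operator of $\tau$ at $\xi$, times a scalar of modulus $p^{\zeta(\xi)-\langle y_0,\xi\rangle}$.

The Satake transform of that Hecke operator has a single dominant term, namely $e^\xi$. Indeed, any other term $e^\eta$ has $|\eta|\le|\xi|$, and $\xi-\eta$ is a non-negative combination of simple coroots. One of those that occur is not orthogonal to $\xi$, since otherwise $|\eta|>|\xi|$. It is then not orthogonal to $y_0$ either. Thus $\langle y_0,\eta\rangle<\langle y_0,\xi\rangle$.

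For $y$ close to $y_0$ and $p$ large, the eigenvalues of $\Gamma_\xi$ therefore have modulus $\asymp p^{\zeta_y(\xi)}$. So $\Gamma_\xi$ is invertible on the range of $E$. It commutes with $h$, because $\xi$ lies in the span of the coroots of $R$. We obtain
$$E=\Gamma_\xi^{-1}\Big(-ET_\xi(1-E)+\chi(T_\xi)E-\sum_{\eta\ne\xi}\Gamma_\eta+E\big(T_\xi-\chi(T_\xi)\big)\Big).$$

Fix $\xi$ long, and then shrink the neighbourhood of $y_0$. We bound the terms on the right in turn.

- By Lemma 6 and (10), $\|\Gamma_\xi^{-1}ET_\xi\|\ll p^{1/4}$.
- Since $|\chi(T_\xi)|\ll p^{|\nu||\xi|}$ and $r(y)>|\nu|+\epsilon$, we have $\|\chi(T_\xi)\Gamma_\xi^{-1}\|\ll p^{-1}$.
- By (10) and (11), $\|\Gamma_\xi^{-1}\Gamma_\eta\|\ll p^{-r/(8|\xi|)}$ for $\eta\ne\xi$.
- The last term is negligible.

This is (6). Finitely many neighbourhoods suffice, so the constants are uniform. ∎
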